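\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{TheoremMain}{Theorem~\ref{thm:main}}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Notation}{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\borb}{b_{\mathrm{orb}}}

\begin{document}

\title{Contactomorphism Groups of Manifolds with Periodic Reeb Flow}
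\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,\xi)$ be a closed contact manifold with a periodic Reeb flow, for example a prequantization circle bundle over a symplectic manifold. We prove that the Reeb flow has infinite order in the fundamental group of the full contactomorphism group $\Cont(M,\xi)$. Nothing is assumed about the dimension, the Chern classes, the fillings or the orderability of $M$, and exceptional orbits are allowed. Equivalently, a contractible positive loop of contactomorphisms is never autonomous. The proof rests on an identity for Hamiltonian fibrations over $S^2$: multiplication by the vertical first Chern class has trace zero. We also treat positive loops of strict contactomorphisms of circle bundles, and give examples in which the theorem is invisible to almost contact topology.
\end{abstract}

\maketitle

\section{Introduction}

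We consider closed connected contact manifolds $(M,\xi=\ker\alpha)$ whose Reeb flow $\phi_t$ is periodic, and scale $\alpha$ so that $\phi_1=\Id$. By \cite{Wad}, the flow is periodic as soon as all its orbits are closed. The basic examples are the circle bundles $M_p$, $p\neq0$, with first Chern class $p[\omega]$ over a closed integral symplectic manifold $(B,\omega)$, on which $\phi$ rotates the fibers. Links of weighted homogeneous isolated singularities give examples with orbits of different periods. Using genus zero Gromov--Witten invariants, we show that the loop $\phi$ always has infinite order in $\pi_1(\Cont(M,\xi))$.

Whether a circle action can be contracted depends on the group in which it is allowed to move. Egi, Maeda and Rosenberg \cite{EMR} prove that the fiber rotation has infinite order in $\pi_1(\mathrm{Isom}(M_p,g))$ for natural metrics $g$, when $\dim B$ is divisible by four and $|p|\gg0$. Casals and Sp\'a\v{c}il \cite{CS} prove infinite order in the group $\Cont(M_p,\alpha)$ of strict contactomorphisms, and Maeda and Rosenberg \cite{MR} obtain this from differential forms on the loop space. These arguments integrate an expression in an invariant metric or an invariant contact form, so they say nothing about homotopies which preserve neither. In the diffeomorphism group the statement is false: the Hopf flow on $S^{2n+1}$, $n\geq1$, lies in $\mathrm{SO}(2n+2)$, so its square is contractible. This leaves the middle term of
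\[
\Cont(M,\alpha)\subset\Cont(M,\xi)\subset\Diff(M),
\]
which is the symmetry group of the contact manifold itself.

For this group, the earlier results that we know all need extra hypotheses. The standard spheres, the subject of a question of Giroux, and $3$-Sasakian manifolds are handled by homotopy theory in \cite{CP,CS}. If $M$ has a Liouville filling satisfying suitable homological or Floer theoretic conditions, one can use fibered Dehn twists \cite{CDK,Ul,DU}. Finally, the conclusion holds if $M$ is orderable in the sense of Eliashberg and Polterovich \cite{EP}, i.e., has no contractible positive loop. Orderability is known for several classes of circle bundles and finite quotients \cite{EP,BKK,CKZ}, but it already fails for the standard spheres \cite{EKP}. Our main result removes all of these hypotheses.

\begin{TheoremMain}
Let $(M,\xi=\ker\alpha)$ be a closed connected contact manifold whose Reeb flow satisfies $\phi_1=\Id$. Then $[\phi]$ has infinite order in $\pi_1(\Cont(M,\xi))$. Moreover, the fibered Dehn twist has infinite order in the compactly supported symplectic mapping class group of the symplectization of $M$.
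\end{TheoremMain}

An autonomous positive loop is the Reeb flow of some contact form. Thus on every closed contact manifold, a contractible positive loop must be generated by a time-dependent Hamiltonian. It also follows that $\pi_1(\Cont(M,\xi))$ is infinite for every closed Sasakian manifold (Corollary~\ref{cor:K}). Since isometries need not preserve $\xi$, the theorem does not formally contain the result of \cite{EMR}; it answers the same question for the full contactomorphism group, in all dimensions and for all $p\ne0$.

The proof depends on one identity. Let $Y\to S^2$ be a Hamiltonian fibration with closed fiber and vertical first Chern class $c$. Then $H^*(Y)$ is a free module over $H^*(S^2)$, and we prove that
\begin{equation}\label{eq:intro}
\tr_{H^*(S^2)}\bigl(c\,\cup\colon H^*(Y)\to H^*(Y)\bigr)=0 .
\end{equation}
Although \eqref{eq:intro} involves only ordinary cohomology, we derive it from the invertibility of Seidel's map \cite{Sei,LMP,McD}. We have not found it in the literature. A contraction of $\phi^k$ would produce a Hamiltonian fibration for which the trace is $\pm k$ times a positive sum of Betti numbers.

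In Section~\ref{section2}, we state the standard results on circle actions and Gromov--Witten invariants that we use. Section~\ref{section3} contains the proofs of \eqref{eq:intro} and of the main theorem. In Section~\ref{section4}, we apply the theorem to circle bundles over twistor spaces of hyperbolic $4$-manifolds, and obtain spheres of contact structures which have infinite order but are formally of finite order. In Section~\ref{section5}, we show that on $M_p$ every positive loop of strict contactomorphisms has infinite order in $\pi_1(\Cont(M_p,\xi))$. Appendix~\ref{appA} constructs the closed symplectic manifold needed when there are exceptional orbits.

\begin{Notation}\quad
\begin{enumerate}
\item[(i)] Cohomology has real coefficients, and $b(X)=\dim H^*(X)$ is the total Betti number.
\item[(ii)] $S^1=\R/\Z$. Loops are smooth and based at $\Id$, and $\phi^k$ is the loop $t\mapsto\phi_{kt}$. Groups of diffeomorphisms have the $C^\infty$ topology, and as usual we take homotopies in them to be smooth. Contactomorphisms preserve the coorientation. A loop $\gamma$ is \emph{positive} if $\alpha(\partial_t\gamma_t)>0$ everywhere.
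\item[(iii)] Hamiltonian vector fields are defined by $\iota_{X_H}\omega=-dH$. The symplectization is $SM=((0,\infty)\times M,d(r\alpha))$. A contactomorphism $f$ with $f^*\alpha=\kappa\alpha$ lifts to $\hat f(r,x)=(r/\kappa(x),f(x))$, which preserves $r\alpha$. The Hamiltonian $r$ generates $\hat\phi_t$.
\end{enumerate}
\end{Notation}

\section{Background material}\label{section2}

\subsection{Background on circle actions}

Let $P$ be a closed symplectic manifold with a circle action generated by $H$. For a component $F$ of the fixed set, let $w_j$ be the weights of the normal bundle, so that $H=H(F)+\pi\sum w_j|z_j|^2$ near $F$. Set $w(F)=\sum w_j$, and let $\lambda^+(F)$ and $\lambda^-(F)$ be the numbers of positive and negative weights. Fix a regular value $a$ and set $W=\{H\le a\}$. Write $H^*(BS^1)=\R[x]$, where $x$ is the Chern class of the weight one representation. The following facts are in \cite{AB,Kir}.

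\begin{enumerate}
\item[(H1)] $H$ is a perfect Morse--Bott function, also equivariantly. In particular, $H^*(P)\to H^*(W)$ is onto, and $H^*_{S^1}(W)$ is a free $\R[x]$-module which surjects onto $H^*(W)$.
\item[(H2)] The restriction $H^*_{S^1}(W)\to\bigoplus_{F\subset W}H^*(F)[x]$ becomes an isomorphism after inverting $x$.
\item[(H3)] With $p_t$ denoting the Poincar\'e polynomial,
\[
p_t\bigl(H^{-1}(a)/S^1\bigr)=\sum_{F\subset W}p_t(F)\,\frac{t^{2\lambda^-(F)}-t^{2\lambda^+(F)}}{1-t^2}.
\]
\end{enumerate}
Formula (H3) comes from comparing the equivariantly perfect functions $H$ and $(H-a)^2$ on $W$. Letting $t\to1$ gives
\begin{equation}\label{eq:kirwan}
b\bigl(H^{-1}(a)/S^1\bigr)=\sum_{F\subset W}b(F)\bigl(\lambda^+(F)-\lambda^-(F)\bigr).
\end{equation}

\subsection{Background on Hamiltonian fibrations}

Let $\psi$ be a loop of Hamiltonian diffeomorphisms of a closed connected symplectic manifold $(P,\omega)$. The associated Hamiltonian fibration over $S^2=D_+\cup D_-$ is
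\begin{equation}\label{eq:clutch}
Y=(D_+\times P)\cup(D_-\times P),\qquad (e^{2\pi it},q)_+\sim(e^{2\pi it},\psi_t(q))_-,
\end{equation}
with the base oriented by $D_+$. Let $u\in H^2(Y)$ be the pullback of the positive generator of $H^2(S^2;\Z)$, and let $c$ be the first Chern class of the vertical tangent bundle. Then $c_1(Y)=c+2u$. The inclusion $i\colon P\to Y$ of a fiber and its Gysin map $i_!$ satisfy $i_!i^*y=uy$ and $i^*i_!=0$.

A symplectic form $\Omega$ on $Y$ is \emph{compatible} if it restricts to $\omega$ on the fibers and induces the natural orientation. Compatible forms exist and form a path connected set \cite[Section~1.1]{McD}. Fix one. For $0\ne C\in H_2(Y;\Z)$, define $\Phi_C\in\mathrm{End}\,H^*(Y)$ in terms of the two-point genus zero Gromov--Witten invariants of $Y$ by
\[
\int_Y\Phi_C(y)\cup y'=\langle y,y'\rangle_{C}.
\]
Let $\Lambda$ be the field of formal series $\sum a_jT^{\lambda_j}$ with $a_j,\lambda_j\in\R$ and $\lambda_j\to\infty$. We use the following results, which hold for every closed $P$.

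\begin{enumerate}
\item[(G1)] $\Phi_C$ has degree $2-2c_1(Y)(C)$. It vanishes unless $C$ is spherical, $\Omega(C)>0$ and $u(C)\geq0$. Only finitely many $\Phi_C$ with $\Omega(C)$ below a given bound are nonzero.
\item[(G2)] For $v\in H^2(Y)$, the operators
\[
v\star\;=\;v\cup{}+\sum_{C}v(C)\,\Phi_C\,T^{\Omega(C)}z^{u(C)}
\]
on $H^*(Y)\otimes\Lambda[[z]]$ commute with each other.
\item[(G3)] Set $S_C=i^*\Phi_Ci_!$. The Seidel map
\[
S=\sum_{u(C)=1}S_C\,T^{\Omega(C)}
\]
is an automorphism of $H^*(P)\otimes\Lambda$.
\item[(G4)] $i^*$ is onto. By the Leray--Hirsch theorem, $H^*(Y)$ is therefore a free module over $R=\R[u]/(u^2)$.
\end{enumerate}

Here (G1) is the dimension formula and Gromov compactness, for an almost complex structure making $Y\to S^2$ holomorphic. By the divisor axiom, $v\star$ is small quantum multiplication by $v$, so (G2) follows from the associativity and graded commutativity of the quantum product \cite{FO,McD,Hir}. Statements (G3) and (G4) are due to Seidel \cite{Sei} and Lalonde, McDuff and Polterovich \cite{LMP}, and in general to McDuff \cite[Theorem~1.1 and Section~2.1]{McD}. Up to a power of $T$, our $S$ is Poincar\'e dual to the map $\Psi_{\phi,\sigma}$ of \cite{McD} under the substitution $e^{-B}\mapsto T^{\omega(B)}$. We make no other use of holomorphic curves.

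\section{Traces and periodic Reeb flows}\label{section3}

In Section~\ref{section3.1}, we prove \eqref{eq:intro}, together with an inequality needed in Section~\ref{section5}. In Section~\ref{section3.2}, we deduce the main theorem.

\subsection{Traces for Hamiltonian fibrations}\label{section3.1}

Let $A$ be an endomorphism of degree two of a finitely generated free graded $R$-module. The trace of $A$ over $R$ is homogeneous of degree two, so it equals $\Tr(A)\,u$ for a real number $\Tr(A)$. This is the ordinary trace, with no signs for the odd part. It is additive over short exact sequences of free modules.

If $Y\to S^2$ is a fiber bundle with $H^*(Y)$ free of finite rank over $R$, and $v\in H^2(Y)$, we write $\Tr(v;Y)$ for $\Tr$ of multiplication by $v$ on $H^*(Y)$. It is linear in $v$.

\begin{Theorem}\label{thm:trace}
Let $Y\to S^2$ be a Hamiltonian fibration with closed connected fiber $P$, and let $\Omega$ be a compatible symplectic form. Then
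\[
\Tr(c;Y)=0,\qquad \Tr([\Omega];Y)>0.
\]
\end{Theorem}

\begin{proof}
Fix $v\in H^2(Y)$ and expand in $z$:
\[
u\star\;=\;u+z\Phi+O(z^2),\qquad v\star\;=\;V+z\Psi+O(z^2).
\]
Here $u$ stands for cup product with $u$, which receives no correction from classes with $u(C)=0$, and
\begin{gather*}
\Phi=\sum_{u(C)=1}\Phi_CT^{\Omega(C)},\qquad
\Psi=\sum_{u(C)=1}v(C)\Phi_CT^{\Omega(C)},\\
V=v\cup{}+\sum_{u(C)=0}v(C)\Phi_CT^{\Omega(C)}.
\end{gather*}
The terms of order zero and one in (G2) give $uV=Vu$ and
\begin{equation}\label{eq:comm}
u\Psi-\Psi u+\Phi V-V\Phi=0 .
\end{equation}

By (G4), $i^*$ has a degree preserving linear right inverse $s$. Then $us=i_!$ and
\[
H^*(Y)=sH^*(P)\oplus i_!H^*(P).
\]
Define endomorphisms $V_0,V_1$ of $H^*(P)\otimes\Lambda$ by $Vs=sV_0+i_!V_1$. Since $V$ commutes with $u$, we have $Vi_!=i_!V_0$, and hence $i^*V=V_0i^*$. The operator $V$ differs from $v\,\cup$ by terms with positive powers of $T$. Therefore
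\begin{equation}\label{eq:const}
\Tr(v;Y)\ \text{ is the coefficient of $T^0$ in }\ \tr V_1\in\Lambda .
\end{equation}

Recall that $S=i^*\Phi i_!$, and set
\[
A=i^*\Phi s,\qquad S'=i^*\Psi i_!=\sum_{u(C)=1}v(C)S_CT^{\Omega(C)}.
\]
Compose \eqref{eq:comm} with $i^*$ on the left, and with either $i_!$ or $s$ on the right. Since $i^*u=0$ and $ui_!=0$, we get
\begin{equation}\label{eq:inter}
SV_0=V_0S,\qquad -S'+AV_0+SV_1-V_0A=0.
\end{equation}
By (G3), this implies $V_1=S^{-1}S'+[V_0,S^{-1}A]$. Thus
\begin{equation}\label{eq:key}
\tr V_1=\tr\bigl(S^{-1}S'\bigr).
\end{equation}

Take $v=c$. If $u(C)=1$, then $c_1(Y)(C)=c(C)+2$, so by (G1) the map $S_C$ has degree $-2c(C)$. Let $\mu$ be multiplication by $j/2$ on $H^j(P)$. Then $S_C\mu-\mu S_C=c(C)S_C$, so $S'=S\mu-\mu S$. Hence
\[
\tr V_1=\tr\bigl(\mu-S^{-1}\mu S\bigr)=0,
\]
and $\Tr(c;Y)=0$ by \eqref{eq:const}.

Now take $v=[\Omega]$. Then $S'=T\,dS/dT$, so the right-hand side of \eqref{eq:key} is the logarithmic derivative $(T\,d/dT)(\det S)/\det S$. Every matrix entry of $S$ contains only positive powers of $T$, and $\det S\neq0$. Thus
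\[
\det S=aT^\nu(1+\text{positive powers of }T),\qquad a\ne0,\quad\nu>0 .
\]
The coefficient of $T^0$ in the logarithmic derivative is $\nu$, so $\Tr([\Omega];Y)=\nu>0$.
\end{proof}

\begin{Remark}
The relations \eqref{eq:inter} are a first order form of the familiar compatibility between Seidel maps and quantum multiplication; compare \cite[Section~1.3]{McD} and the shift operators of \cite{Ir}. The step that matters here is to take their trace and pass to the classical term. All operators in the proof preserve parity, so the trace of $c$ vanishes on $H^{\rm ev}(Y)$ and on $H^{\rm odd}(Y)$ separately.
\end{Remark}

\subsection{The main theorem}\label{section3.2}

Let $(M,\alpha)$ be closed and connected with $\phi_1=\Id$. Choose a smooth function $h(r)$ with $h'=1$ for $r\le1$ and $h'=0$ for $r\geq2$. Its Hamiltonian flow on $SM$ is $\tau_t(r,x)=(r,\phi_{th'(r)}(x))$. The \emph{fibered Dehn twist} $\tau=\tau_1$ has compact support. We write $\pi_0(\Symp_c(SM))$ for the group of compactly supported symplectomorphisms modulo compactly supported symplectic isotopy.

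\begin{Theorem}\label{thm:main}
Let $(M,\xi=\ker\alpha)$ be a closed connected contact manifold whose Reeb flow satisfies $\phi_1=\Id$. Then $[\phi]$ has infinite order in $\pi_1(\Cont(M,\xi))$, and $[\tau]$ has infinite order in $\pi_0(\Symp_c(SM))$.
\end{Theorem}

The proof comes after a lemma and three propositions. Both assertions reduce to the nonexistence of the following object.

\begin{Definition}
Let $\gamma$ be a loop in $\Cont(M,\alpha)$, so that $\hat\gamma_t(r,x)=(r,\gamma_t(x))$. A \emph{cutoff} of $\gamma$ is a loop $\psi$ of symplectomorphisms of $SM$ such that, for some $0<r_0<r_1$,
\[
\psi_t=\hat\gamma_t\ \text{ on }\{r\le r_0\},\qquad \psi_t=\Id\ \text{ on }\{r\geq r_1\}.
\]
\end{Definition}

The next lemma is a version of a construction of Biran and Giroux; see \cite[Section~2.3]{DU}.

\begin{Lemma}\label{lem:cutoff}
If a loop $\gamma$ in $\Cont(M,\alpha)$ is contractible in $\Cont(M,\xi)$, then it has a cutoff. If $[\tau]^k=1$, then $\phi^k$ has a cutoff.
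\end{Lemma}

\begin{proof}
Let $f_{s,t}$, $(s,t)\in[0,1]\times S^1$, be contactomorphisms with $f_{0,t}=f_{s,0}=\Id$ and $f_{1,t}=\gamma_t$. For fixed $t$, the isotopy $s\mapsto\hat f_{s,t}$ preserves $r\alpha$. It is therefore Hamiltonian, with Hamiltonian $G_{s,t}$ equal to $r\alpha$ evaluated on the generating vector field. Note that $G_{s,0}=0$. Choose a compactly supported function $\chi(r)$ which equals one near the compact set $\bigcup_{s,t}\hat f_{s,t}([1/2,2]\times M)$. Let $g_t$ be the time one map of the Hamiltonian $s\mapsto\chi G_{s,t}$. Then $g$ is a loop of symplectomorphisms supported in a fixed compact set, and $g_t=\hat\gamma_t$ on $[1/2,2]\times M$. In particular, $g_t$ preserves each side of $\{r=1\}$. Set $\psi_t=\hat\gamma_t$ for $r\le1$ and $\psi_t=g_t$ for $r\geq1$.

For the second statement, let $g_t$, $0\le t\le1$, be a compactly supported symplectic isotopy from $\Id$ to $\tau^k$ which is constant near $t=0,1$. Then $\psi_t=g_t^{-1}\tau_{kt}$ is a cutoff of $\phi^k$.
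\end{proof}

To apply Theorem~\ref{thm:trace}, we need a closed manifold. The following is proved in Appendix~\ref{appA}.

\begin{Proposition}\label{prop:P}
For any $0<r_0<r_1$, there is a closed connected symplectic manifold $P$ with a circle action generated by a function $H$, such that $H^{-1}(I)$ is equivariantly symplectomorphic to $I\times M\subset SM$, with $H=r$, for an open interval $I\supset[r_0,r_1]$.
\end{Proposition}

If $\phi$ is free, $P$ is just the symplectic cut \cite{Ler} of $SM$ at two levels. In general, we denote the action on $P$ by $\phi$ as well, and set
\[
W=\{H\le r_0\},\qquad U=\{H>r_1\}.
\]

\begin{Proposition}\label{prop:zero}
Let $\gamma$ have a cutoff $\psi$ with constants $r_0,r_1$, and let $P$ be as in Proposition~\ref{prop:P}. Suppose that $\hat\gamma$ extends from $W\cap H^{-1}(I)$ to a Hamiltonian loop on $W$. Let $Y_W\to S^2$ be the bundle with fiber $W$ clutched by this extension, and let $c$ be its vertical first Chern class. Then $H^*(Y_W)$ is free over $R$, and $\Tr(c;Y_W)=0$.
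\end{Proposition}

\begin{proof}
Extend $\psi$ to a loop of symplectomorphisms of $P$, using the given loop on $W$ and the identity on $U$. At each time, the closed one-form generating $\psi$ vanishes on $U$ and is exact on $W$. For small $\epsilon$, the open set $\{H<r_1+\epsilon\}$ deformation retracts to $W$, and meets $U$ in the connected set $(r_1,r_1+\epsilon)\times M$. By the Mayer--Vietoris sequence, the one-form is exact on $P$. Thus $\psi$ is Hamiltonian.

The associated fibration $Y$ contains $Y_W$ and $S^2\times U$ as subbundles. By (G4) and (H1), the composite $H^*(Y)\to H^*(P)\to H^*(W)$ is onto. The Leray--Hirsch theorem then shows that $H^*(Y_W)$ is free over $R$, with a basis consisting of restrictions of classes on $Y$. In particular, $H^*(Y)\to H^*(Y_W)$ is onto, and its kernel is the compactly supported cohomology $H^*_c(Y\setminus Y_W)$.

The complement of $S^2\times U$ in $Y\setminus Y_W$ is a bundle with fiber $(r_0,r_1]\times M$, so it has no compactly supported cohomology. Hence extension by zero identifies $H_c^*(S^2\times U)$ with $H^*_c(Y\setminus Y_W)$. We obtain an exact sequence
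\[
0\longrightarrow R\otimes H_c^*(U)\longrightarrow H^*(Y)\longrightarrow H^*(Y_W)\longrightarrow0
\]
of $H^*(Y)$-modules, all free over $R$. On the first term, $c$ acts as $1\otimes c_1(TU)$, which has trace zero. Therefore $\Tr(c;Y_W)=\Tr(c;Y)$, and this vanishes by Theorem~\ref{thm:trace}.
\end{proof}

We now compute the same trace directly for the Reeb loop. For $g\in S^1$, let $M^g$ be the fixed set of $\phi_g$. It is empty for all but finitely many $g$. Set
\[
\borb(M)=\sum_{g\in S^1}b\bigl(M^g/S^1\bigr).
\]
The term $g=0$ shows that $\borb(M)>0$.

\begin{Proposition}\label{prop:nonzero}
If $Y_W$ is clutched by the loop $\phi^k$ on $W$, then $\Tr(c;Y_W)=\pm k\,\borb(M)$.
\end{Proposition}

\begin{proof}
The bundle $Y_W$ is the pullback of $ES^1\times_{S^1}W\to BS^1$ by a map $S^2\to BS^1$ under which $x$ pulls back to $\pm ku$. By (H1),
\[
H^*(Y_W)=H^*_{S^1}(W)\otimes_{\R[x]}R,
\]
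and $c$ is the image of the equivariant Chern class $c_1^{S^1}(TW)$. The trace of this class over $\R[x]$ can be computed after inverting $x$, so we may use (H2). On $H^*(F)[x^{\pm1}]$ the class acts as $w(F)x+c_1(TP|_F)$, and the second summand is nilpotent. Thus
\begin{equation}\label{eq:weights}
\Tr(c;Y_W)=\pm k\sum_{F\subset W}b(F)\,w(F).
\end{equation}

For $g\in S^1$, the fixed set $P^g$ of $\phi_g$ is a union of closed invariant symplectic submanifolds. It contains every $F$, and the normal weights of $F$ in $P^g$ are those $w_j$ with $w_jg=0$ in $S^1$. Let $\lambda_g^\pm(F)$ count the positive and negative ones. The value $r_0$ is regular for $H|_{P^g}$, with level set $M^g$. Applying \eqref{eq:kirwan} to $P^g$ gives
\[
b\bigl(M^g/S^1\bigr)=\sum_{F\subset W}b(F)\bigl(\lambda_g^+(F)-\lambda_g^-(F)\bigr).
\]
Exactly $|w_j|$ elements $g\in S^1$ satisfy $w_jg=0$. Hence $\sum_g\bigl(\lambda_g^+(F)-\lambda_g^-(F)\bigr)=w(F)$. Summing over $g$ shows that the sum in \eqref{eq:weights} equals $\borb(M)$.
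\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Proposition~\ref{prop:P}]
Suppose that $k\neq0$, and that either $\phi^k$ is contractible in $\Cont(M,\xi)$ or $[\tau]^k=1$. By Lemma~\ref{lem:cutoff}, $\phi^k$ has a cutoff. Take $P$ as in Proposition~\ref{prop:P}. The circle action on $P$ extends $\hat\phi^k$ to a Hamiltonian loop on $W$. Propositions~\ref{prop:zero} and~\ref{prop:nonzero} now give $k\,\borb(M)=0$, a contradiction.
\end{proof}

For the boundary of an ellipsoid in $\C^{n+1}$ with integral weights $w_0,\dots,w_n>0$, we have $\borb(M)=\sum w_j$. In this case the obstruction is the Maslov index of the loop.

\begin{Corollary}\label{cor:K}
Let $(M,\alpha)$ be a closed connected contact manifold whose Reeb flow preserves a Riemannian metric, for example a Sasakian manifold. Then $\pi_1(\Cont(M,\xi))$ is infinite.
\end{Corollary}

\begin{proof}
The closure of the Reeb flow in the isometry group is a torus preserving $\alpha$. A rational element $\zeta$ of its Lie algebra close to the Reeb field has a periodic flow and satisfies $\alpha(\zeta)>0$. It is the Reeb field of $\alpha/\alpha(\zeta)$, so Theorem~\ref{thm:main} applies.
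\end{proof}

\section{The hyperbolic twistor example}\label{section4}

Let $\mathcal C(M)$ be the space of cooriented contact structures on $M$. By Gray's theorem, $f\mapsto f_*\xi$ defines a fibration $\Diff(M)\to\mathcal C(M)$ with fiber $\Cont(M,\xi)$. Theorem~\ref{thm:main} thus shows that $\pi_2(\mathcal C(M),\xi)$ is infinite whenever a periodic Reeb flow has finite order in $\pi_1(\Diff(M))$. This extends the result of \cite{CP} for $3$-Sasakian manifolds. We now give examples where the resulting class cannot be detected rationally in the space $\mathcal A(M)$ of almost contact structures.

\subsection{The contact structures}

Let $X$ be a closed connected spin hyperbolic $4$-manifold, such as the Davis manifold \cite{RT}. The unit sphere bundle $\pi\colon M\to X$ of the positive spinor bundle is a principal $\mathrm{Sp}(1)$-bundle. The Levi-Civita connection $A$ gives a splitting $TM=\mathfrak{sp}(1)\oplus\pi^*TX$. For a unit vector $v\in S^2\subset\mathfrak{sp}(1)$, set $\alpha_v=\langle A,v\rangle$. Since the curvature of $X$ is constant and nonzero,
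\begin{equation}\label{eq:twistor}
\xi_v=\ker\alpha_v=v^\perp\oplus\pi^*TX,\qquad d\alpha_v=\kappa_1\sigma_v+\kappa_2\omega_v
\end{equation}
for nonzero constants $\kappa_1,\kappa_2$. Here $\sigma_v$ is the area form of $v^\perp$, and $\omega_v$ is the unit self-dual form determined by $v$ and the point of $M$.

Thus $\alpha_v$ is a contact form, and its Reeb flow is the action of $\exp(tv)$. The orbit space $B$ is the twistor space of $X$ with Reznikov's symplectic form \cite{Rez}. It satisfies $c_1(B)=0$ \cite{FP}.

\subsection{The sphere of contact structures}

\begin{Theorem}
The sphere $\Sigma\colon v\mapsto\xi_v$ has infinite order in $\pi_2(\mathcal C(M))$ and finite order in $\pi_2(\mathcal A(M))$.
\end{Theorem}

\begin{proof}
On $\mathrm{Sp}(1)\subset\Diff(M)$, the Gray fibration is the Hopf map $\mathrm{Sp}(1)\to S^2$ followed by $\Sigma$. The boundary homomorphism therefore takes $[\Sigma]$ to the class of the Reeb loop, up to sign. The first statement follows from Theorem~\ref{thm:main}.

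The right-hand sides of \eqref{eq:twistor} make sense, with the same constants, when $TX$ is replaced by any Euclidean $4$-plane bundle with a spin structure, and they are natural under pullback. Such bundles over $X$ are classified by the second Chern classes of the two spinor bundles, or equivalently by $e$ and $p_1$. Since $p_1(X)=0$, we have $TX\cong f^*TS^4$ for a map $f\colon X\to S^4$ of degree $\chi(X)/2$. Hence $\Sigma$ is the pullback of a sphere $\Sigma'$ of almost contact structures on the bundle $\mathfrak{sp}(1)\oplus\pi^*TS^4\cong TS^7$ over $S^7$.

This bundle is trivial, so $[\Sigma']$ lies in $\pi_2(\mathrm{Map}(S^7,Q))$ with $Q=\mathrm{SO}(7)/\mathrm U(3)$. Evaluation at a point gives an exact sequence
\[
\pi_9(Q)\longrightarrow\pi_2(\mathrm{Map}(S^7,Q))\longrightarrow\pi_2(Q).
\]
The first group is finite, since $\pi_9(\mathrm{SO}(7))$ and $\pi_8(\mathrm U(3))$ are finite. The last group injects into $\pi_1(\mathrm U(3))$. The image of $[\Sigma']$ there is, up to sign, the Chern number of the bundle $v\mapsto\xi_v(q)$ over $S^2$, for a fixed $q\in M$. The $\mathrm{Sp}(1)$-action identifies this bundle with the restriction of $TB$ to a twistor fiber, so its Chern number is zero. Therefore $[\Sigma']$ has finite order, and so does its pullback.
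\end{proof}

\section{The Boothby--Wang case}\label{section5}

In this section the Reeb action is free. Thus $M$ is a circle bundle over a symplectic manifold $(B^{2n},\omega)$, and $d\alpha$ is the pullback of $\omega$. Here the inequality in Theorem~\ref{thm:trace} allows us to treat time-dependent loops.

\begin{Theorem}
Every positive loop in $\Cont(M,\alpha)$ has infinite order in $\pi_1(\Cont(M,\xi))$.
\end{Theorem}

\begin{proof}
Iterates of positive loops are positive, so it suffices to show that a positive loop $\gamma$ in $\Cont(M,\alpha)$ is not contractible in $\Cont(M,\xi)$. The maps $\gamma_t$ commute with the Reeb flow and cover a Hamiltonian loop on $B$. Let $Z\to S^2$ be the Hamiltonian fibration of this loop, with vertical Chern class $c_Z$. Clutching $M$ by $\gamma$ as in \eqref{eq:clutch} gives a principal circle bundle $\hat Z\to Z$.

We first construct a connection on $\hat Z$. The function $g_t(x)=\alpha(\partial_t\gamma_t(x))$ is invariant under the Reeb flow, and $\delta=\min g>0$. The clutching map pulls $\alpha$ back to $\alpha+g_t\,dt$. Use polar coordinates $\rho e^{2\pi it}$ on $D_+$, and choose a nondecreasing function $\beta(\rho)$ which is $0$ near $0$ and $1$ near $1$. Then
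\[
\theta=\alpha+\beta(\rho)g_t\,dt\ \text{ on }D_+\times M,\qquad \theta=\alpha\ \text{ on }D_-\times M
\]
is a connection form. Its curvature $d\theta$ is a closed form on $Z$ which restricts to $\omega$ on the fibers.

Let $\sigma$ be a positive area form on $S^2$ of total area one, and set
\[
\Omega=d\theta+\delta\bigl(\sigma-\beta'(\rho)\,d\rho\wedge dt\bigr),
\]
where $\beta'$ is extended by zero over $D_-$. Then $[\Omega]=[d\theta]$, and
\[
\Omega^{n+1}=(n+1)\,\omega^n\wedge\bigl(\delta\sigma+(g_t-\delta)\beta'(\rho)\,d\rho\wedge dt\bigr)>0 .
\]
Thus $\Omega$ is a compatible symplectic form on $Z$. Theorem~\ref{thm:trace} gives
\begin{equation}\label{eq:Z}
\Tr(c_Z;Z)=0,\qquad\Tr([d\theta];Z)>0 .
\end{equation}

Now suppose that $\gamma$ is contractible. By Lemma~\ref{lem:cutoff} it has a cutoff. Take $P$ to be the symplectic cut of $SM$ at a level below $r_0$ and a level above $r_1$. Then $W$ is the disc bundle over $B$ associated to $M$. The loop $\hat\gamma$ preserves $r$ and commutes with the circle action, so it descends to a Hamiltonian loop on $W$. The bundle $Y_W$ is the disc bundle over $Z$ associated to $\hat Z$. Hence $H^*(Y_W)=H^*(Z)$, and under this identification $c=c_Z\pm[d\theta]$. By \eqref{eq:Z}, $\Tr(c;Y_W)\neq0$. This contradicts Proposition~\ref{prop:zero}.
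\end{proof}

\appendix

\section{The proof of Proposition~\ref{prop:P}}\label{appA}

If there are exceptional orbits, cutting $SM$ at a level produces an orbifold. We avoid this by first removing the stabilizers, one order at a time, with cuts by auxiliary local circle actions. This is an equivariant form of the resolution method of Niederkr\"uger and Pasquotto \cite{NP}.

\begin{Lemma}\label{lem:step}
Let $X$ be a symplectic manifold with a circle action $\phi$ generated by a proper map $H\colon X\to(a_-,a_+)$. Let $a\in(a_-,a_+)$, and suppose that all stabilizers on $H^{-1}(a)$ have order at most $m$. Then for small $\epsilon>0$ there is a symplectic manifold $X'$ with a circle action generated by a proper map $H'\colon X'\to(a-\epsilon,a_+)$, such that
\begin{enumerate}
\item[(i)] $\{H'>a\}$ is equivariantly symplectomorphic to $\{H>a\}$, with $H'=H$;
\item[(ii)] every point with $H'<a$ has a stabilizer of order at most $m-1$.
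\end{enumerate}
For $m=1$, condition {\rm(ii)} says that $\{H'<a\}$ is empty.
\end{Lemma}

\begin{proof}
By properness and the slice theorem, there is $\delta>0$ with $[a-2\delta,a+2\delta]\subset(a_-,a_+)$ such that all stabilizers on $\{|H-a|<2\delta\}$ have order at most $m$. Let $Z$ be the fixed set of $\phi_{1/m}$ in this open set. It is a union of symplectic submanifolds, it consists of the points there whose stabilizer has order exactly $m$, and $S^1/\Z_m$ acts freely on it.

Give the symplectic normal bundle $N$ of $Z$ an invariant compatible Hermitian structure. Then $N=\bigoplus_{j=1}^{m-1}N_j$, where $\phi_{1/m}$ acts on $N_j$ by $e^{-2\pi ij/m}$. Let $\beta_t$ act on $N_j$ by $e^{2\pi ijt}$. Choose a $\phi$-invariant unitary connection preserving this splitting. The associated coupling form on $N$ is symplectic near the zero section and invariant under $\phi$ and $\beta$, and $\beta$ is generated by
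\[
K=\pi\sum_j j\,|v_j|^2 .
\]
The equivariant symplectic neighborhood theorem identifies a neighborhood of the zero section with a tubular neighborhood of $Z$ in $X$. We take it invariant under $\phi$ and $\beta$, and so thin that $H$ varies by less than $\delta/2$ on each fiber. Since $K$ is $\phi$-invariant, both actions preserve $H$ and $K$.

For small $\epsilon<\delta$, the subset
\[
\mathcal U=\{K<2\epsilon,\ |H-a|<\delta\}
\]
of the tubular neighborhood has compact closure in that neighborhood. As $\phi_{1/m}\beta_{1/m}=\Id$, the formula
\[
\rho_s=\phi_{s/m}\beta_{s/m},\qquad s\in\R/\Z,
\]
defines a circle action on $\mathcal U$, generated by $(H+K)/m$. It is free, because it covers the free action of $S^1/\Z_m$ on $Z$.

Let $X_\epsilon=\{H>a-\epsilon\}$. On the set $D=\{q\in\mathcal U\cap X_\epsilon:H(q)+K(q)\le a\}$ we have $K<\epsilon$ and $a-\epsilon<H\le a$. Hence $D$ is closed in $X_\epsilon$, and we can perform the symplectic cut \cite{Ler} along its boundary. That is, we define $X'$ by deleting from $X_\epsilon$ the points of $D$ with $H+K<a$, and collapsing the $\rho$-orbits in the hypersurface $H+K=a$. Since $\rho$ is free, $X'$ is a smooth symplectic manifold. Since $\phi$ commutes with $\rho$, it descends to $X'$, where it is generated by the function $H'$ induced by $H$. This function is proper, because $X'$ is a quotient of a closed subset of $X_\epsilon$. Nothing has changed where $H>a$, which proves (i).

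For (ii), note that $K=0$ on $Z$, so all points of $Z$ with $H<a$ have been deleted. A point of $\{H'<a\}$ which does not come from the hypersurface therefore has a stabilizer of order less than $m$. Any other point of $\{H'<a\}$ is the $\rho$-orbit of some $q\in\mathcal U$ with $K(q)=a-H(q)>0$. Thus $q$ has a nonzero component in some $N_j$. Suppose that $\phi_t(q)=\rho_s(q)$. Projecting to $Z$ shows that $t-s/m\in\frac1m\Z$. After changing $s$ by an integer, we may assume that $s=mt$. Then $\beta_t(q)=q$, so $jt\in\Z$. The stabilizer has order at most $j\le m-1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:P}]
Start with $X=SM$ and $H=r$. Since $M$ is compact and the Reeb field has no zeros, the stabilizers have order at most some $m$. Apply Lemma~\ref{lem:step} at $a=r_0/2$. Apply it again, with $m-1$ in place of $m$, at a level in $(a-\epsilon,a)$, and continue. After $m$ steps there are no points below the last level used. The Hamiltonian is then bounded below and proper as a map to $\R$, and the part of the manifold above $r_0/2$ is unchanged.

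Now repeat the procedure for the inverse action, generated by $-H$, starting at the level $H=2r_1$. The result is a closed symplectic manifold in which the preimage of $I=(r_0/2,2r_1)$ is $I\times M$. Let $P$ be the component containing this set.
\end{proof}

\end{document}
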